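\documentclass[11pt]{article}

\usepackage{amsfonts,amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{claim}{Claim}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}

\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\FRAC}{\mathrm{FRAC}}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\title{Optimal Deterministic Online Matching on the Line}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study online matching on the line. There are $n$ servers at known points, requests arrive one at a time, and each request must be matched immediately to a server that is still free. The goal is to minimize the total distance. The competitive ratio of this problem was known to lie between $\Omega(\sqrt{\log n})$ and $O(\log n)$.

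We close this gap by giving a \emph{deterministic} $O(\sqrt{\log n})$-competitive algorithm. The ratio is optimal up to a constant factor, even among randomized algorithms.

Our first step resembles the rationing of capacity by waiting times, as studied by Braverman, Chen and Kannan. We let a waiting time build up over each stretch of saturated servers, and let its slope, slightly tilted, carry the excess demand to the ends of the stretch. This produces a fractional matching whose cost is within a factor $O(\sqrt{\log n})$ of the optimum.

Next, we show that these dynamics are stable: at most points of the line, the fractional part of the flow makes few large moves.

Finally, we use stability to round the dynamics without randomness, at no asymptotic loss. Each part of the line chooses between two rounding thresholds by consulting $O(\log\log n)$ neighborhoods of doubly exponentially growing sizes.
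\end{abstract}

\section{Introduction}\label{sec:intro}

In online metric matching, $n$ servers are placed in a metric space and requests arrive over time. Each request is assigned, irrevocably and before the next one is seen, to a server that has not been used. The algorithm pays the distance between the two, and is compared with the best matching in hindsight. One may think of parking spots and drivers, or of hospital slots and patients. In general metrics the best deterministic competitive ratio is $2n-1$ \cite{KP93,KMV94}.

The line is the most studied special case. Kalyanasundaram and Pruhs \cite{KP98} conjectured that it admits a constant ratio, and for many years no sublinear deterministic bound was known. A sequence of improvements \cite{ABNPS14,NR17} led to Raghvendra's $O(\log n)$-competitive deterministic algorithm \cite{R18}. Peserico and Scquizzato \cite{PS23} then refuted the conjecture by proving that every algorithm, deterministic or randomized, has ratio $\Omega(\sqrt{\log n})$. There was reason to suspect that $\log n$ was the right deterministic answer: Antoniadis, Fischer and T\"onnis \cite{AFT18} proved an $\Omega(\log n)$ lower bound for a class of local algorithms that includes the deterministic algorithms known at the time. We show that the right answer is $\sqrt{\log n}$.

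Our approach has a parallel in a different problem. Braverman, Chen and Kannan \cite{BCK14} consider hospitals with fixed quotas, and let the waiting time of a hospital rise when its demand exceeds its quota. The waiting times act as prices. In the equilibrium they reach, every hospital with a positive wait is saturated, and every connected group of hospitals contains one with no wait. Convergence follows from a potential function that falls at a rate governed by the imbalance of demand. Our dynamics on the line are similar. In our setting the demand is adversarial, and what we must bound is the total distance over which the dynamics move it.

The problem is defined formally in Section~\ref{sec:model}. Three features of our approach are worth describing first.

\paragraph{Waiting times as a guide.}
Nobody actually waits in our problem. When a request lands among saturated servers, we raise an imaginary waiting time in the shape of a tent. The tent peaks at the request and vanishes at the nearest unsaturated server on each side, and the request flows down its two slopes. If many requests are still to come under the tent, this step reduces a potential function. Otherwise the same stretch can see only a few more steps of this length.

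\paragraph{A slight tilt.}
A step that follows the slopes exactly conserves the integral of the flow. Past mistakes are then spread over longer and longer stretches, and can be paid for again at each of $\log n$ scales. We therefore tilt each step by a factor $1\pm\Theta(1/\sqrt{\log n})$, in the direction that moves the median flow toward zero.

\paragraph{No fixed rounding threshold.}
A fractional matching on the line is easily rounded with a random threshold. With a known threshold, however, the adversary can try to keep a long stretch hovering around it, so that tiny fractional moves cause expensive integral ones. Letting each stretch choose its own threshold does not suffice, because neighbors that chose differently must pay when they merge. Stretches have to agree well before they meet, and this is where our algorithm is not local.

\subsection{Main results}

\subsubsection*{Letting waiting times route the requests}

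We first bound the cost of the dynamics, which may split a request among several servers.

\smallskip\noindent
{\sc Theorem \ref{thm:frac}.} (rephrased) \emph{The tilted waiting-time dynamics maintain a fractional matching of cost $O(\sqrt{\log n})\cdot\OPT$.}
\smallskip

This is proved in Section~\ref{sec:dynamics}.

\subsubsection*{How often does the fractional part move?}

For rounding we need more than a bound on the cost. We divide the line into \emph{pieces}, which merge over time, and give each piece a \emph{score} that indicates which of two rounding thresholds it is close to.

\smallskip\noindent
{\sc Theorem \ref{thm:stable}.} (rephrased) \emph{Fix an accuracy and an integer $m\geq1$. Outside a set of length $O(\OPT/\sqrt m)$, the scores can be approximated in hindsight by labels whose changes affect total length $O(\sqrt m\cdot\OPT)$.}
\smallskip

This is proved in Section~\ref{sec:stable}.

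\subsubsection*{Rounding without randomness}

The labels depend on the future. We show that running medians over a few neighborhoods are a good enough substitute, and obtain our main result.

\smallskip\noindent
{\sc Theorem \ref{thm:main}.} \emph{There is a deterministic $O(\sqrt{\log n})$-competitive algorithm for online matching on the line.}
\smallskip

This is proved in Section~\ref{sec:round}. Together with \cite{PS23}, it shows that the competitive ratio of the problem is $\Theta(\sqrt{\log n})$, and that randomization helps by at most a constant factor.

\subsection{Discussion and open problems}

Our guarantee has no additive term and no dependence on the spacing of the servers. The algorithm needs no estimate of the optimal cost. Its hidden constant is large, and we have made no attempt to reduce it. It would be interesting to find an optimal algorithm as simple as that of \cite{R18}.

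In view of \cite{AFT18}, some departure from local decisions is to be expected. Ours is substantial: a decision about a short stretch may depend on events in a neighborhood that is polynomially longer. How much of this is necessary? For instance, one may ask for the best deterministic ratio when a decision about a stretch of length $\ell$ may only use events within distance $C\ell$.

Finally, both the tent and the rounding use the order of the line. It is natural to ask whether the same deterministic bound holds on the circle, or on trees with a bounded number of leaves.

\subsection{Additional related work}

The first super-$9$ lower bound on the line is in \cite{FHK05}. In \cite{KN03} it is shown that the work function algorithm has ratio $\Omega(\log n)$. The upper bounds preceding \cite{R18} were $O(n^{0.59})$ \cite{ABNPS14} and $O(\log^2 n)$ \cite{NR17}. In \cite{GL12} the authors give randomized $O(\log n)$-competitive algorithms for the line, one of which is based on the Harmonic rule. That rule chooses between the two neighboring free servers with probability inversely proportional to their distances. Without the tilt, our dynamics are a fractional version of it, and also an instance of the divisible sandpile of \cite{LP09}.

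Better bounds are known in easier models. With recourse, a constant ratio is possible on the line \cite{MN20}. With stochastic requests, a constant ratio is possible on trees \cite{GGPW19} and, by recent work, in general metrics \cite{FK26,FMV26}. In \cite{CEFJ15,AAP23} prices are posted to selfish requests on the line, and ratios logarithmic in the aspect ratio or in $n$ are obtained. Our waiting times, in contrast, are internal to the algorithm.

We use several known devices. Following a simulated set of free servers through a minimum-cost matching, as in Lemma~\ref{lem:plan}, is standard; see \cite{GL12,ACEPS20}. The quantile maximal function of Section~\ref{sec:cost} goes back to John and to Str\"omberg \cite{S79}. The stopping-time arguments of Section~\ref{sec:stable} follow the proofs of jump inequalities for martingales \cite{L76,JKRW98}. We prove what we need of all three.

\section{The Online Matching Problem on the Line}\label{sec:model}

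An instance is specified as follows.
\begin{itemize}
\item The \emph{servers} are points $s_1,\dots,s_n\in\bR$, not necessarily distinct, known in advance. We assume $n\geq2$.
\item The \emph{requests} $r_1,\dots,r_n\in\bR$ arrive in this order. At time $t$ the algorithm matches $r_t$ to an unused server and pays the distance between them.
\item $\OPT$ is the minimum cost of a perfect matching between requests and servers. An algorithm is \emph{$\alpha$-competitive} if it always pays at most $\alpha\cdot\OPT$.
\end{itemize}

\begin{remark}
Sequences with fewer than $n$ requests are covered too. Append a request at each server that the optimal matching leaves unused. This does not increase $\OPT$ and does not decrease the algorithm's cost.
\end{remark}

We write $|A|$ for the Lebesgue measure, or \emph{length}, of $A\subseteq\bR$. Logarithms are in base $2$, and all constants in $O(\cdot)$ are absolute. For a finite multiset $X$, let $N_X(x)$ be the number of its points in $(-\infty,x]$. For multisets of equal size, the minimum cost of a perfect matching is well known to be $W(X,Y)=\int|N_X-N_Y|$. Let
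$$G_t=N_{\{r_1,\dots,r_t\}}-N_{\{s_1,\dots,s_n\}}\qquad\text{and}\qquad F^*=G_n .$$
Thus $F^*$ is integer-valued and $\OPT=\int|F^*|$.

It is convenient to let an algorithm change its mind about where the free servers should be, provided that it pays for the change.

\begin{definition}
A \emph{plan} is a sequence of multisets $Y_0,\dots,Y_n$ in which $Y_0$ is the multiset of servers, and $Y_t$ has $n-t$ points and depends only on $r_1,\dots,r_t$. Its \emph{flow} at time $t$ is $F_t=G_t+N_{Y_t}$, and its \emph{cost} is $\sum_t\int|F_t-F_{t-1}|$.
\end{definition}

\begin{lemma}\label{lem:plan}
For every plan there is a deterministic online algorithm that pays at most the cost of the plan.
\end{lemma}

\begin{proof}
Let $X_t$ be the multiset of free servers after time $t$. Match $r_t$ to its partner $x$ in a minimum-cost matching between $Y_t+r_t$ and $X_{t-1}$. Then
$$|r_t-x|+W(X_t,Y_t)\leq W(X_{t-1},Y_t+r_t)\leq W(X_{t-1},Y_{t-1})+\int|F_t-F_{t-1}|,$$
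because $F_t-F_{t-1}=N_{Y_t+r_t}-N_{Y_{t-1}}$. Sum over $t$ and use $X_0=Y_0$.
\end{proof}

\section{The Waiting-Time Dynamics}\label{sec:dynamics}

In this section each request has mass $1$ and each server has capacity $1$. Servers at the same point are treated as one server with their total capacity. A server is \emph{saturated} if it has no capacity left.

\subsection{Routing requests along tents}

At any moment, let $K(x)$ be the remaining capacity in $(-\infty,x]$. Let $R(x)$ be the request mass in $(-\infty,x]$ that has not been served yet, including requests that have not arrived. The \emph{flow} and the \emph{error} are
$$f=F^*-R+K\qquad\text{and}\qquad e=F^*-f=R-K .$$
The flow is the served request mass minus the used capacity in $(-\infty,x]$, so the algorithm knows it. The error is used only in the analysis. We write $K_t,f_t,e_t$ for these functions once $r_t$ has been served. Then $f_t=G_t+K_t$, $f_0=0$, $e_0=F^*$ and $e_n=0$.

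A \emph{block} is a maximal interval on which $K$ is constant. Its finite endpoints are unsaturated servers. As servers become saturated, blocks merge, and they never split. We will repeatedly use the following fact:
\begin{equation}\label{equ:mono}
\text{on each block, $e$ is non-decreasing, and its increments are the unserved request mass.}
\end{equation}

Let $\kappa=1/(48\sqrt{\log n})$. A request $r$ is served in \emph{steps}, repeated until all of its mass is served.
\begin{enumerate}
\item If there is an unsaturated server at $r$, serve as much as possible there.
\item Otherwise, if the block containing $r$ is unbounded, serve as much as possible at its finite endpoint. (Such an endpoint exists because some capacity remains.)
\item Otherwise $r$ lies in the interior of a bounded block $B=[a,b)$. Make a \emph{tent step}, with a \emph{height} $\beta>0$ and a \emph{tilt} $\sigma\in[-1,1]$: serve mass
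$$\lambda=(1+\kappa\sigma)\frac{\beta}{r-a}\ \text{ at } a\qquad\text{and}\qquad\lambda'=(1-\kappa\sigma)\frac{\beta}{b-r}\ \text{ at } b .$$
\end{enumerate}
In a tent step the waiting time rises by $\beta$ at $r$, by $0$ at $a$ and $b$, and linearly in between. Up to the tilt, the two masses are the two slopes. The step costs exactly $2\beta$. It lowers $f$ by $\lambda$ on $[a,r)$ and raises $f$ by $\lambda'$ on $[r,b)$. We write $f^+$ and $e^+$ for the functions after the step.

We now choose $\sigma$ and $\beta$. For $\beta>0$, the lower median of $f^+$ on $B$ is continuous in $(\beta,\sigma)$ and strictly decreasing in $\sigma$. Let $\sigma(\beta)=-1$ if this median is at most $0$ at $\sigma=-1$, let $\sigma(\beta)=1$ if it is at least $0$ at $\sigma=1$, and otherwise let $\sigma(\beta)$ make it $0$. This function of $\beta$ is continuous, and it guarantees that
\begin{equation}\label{equ:tilt}
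\begin{aligned}
\sigma&=-1&&\text{if $f^+<0$ on more than half of $B$,}\\
\sigma&=+1&&\text{if $f^+>0$ on more than half of $B$.}
\end{aligned}
\end{equation}
Take the smallest $\beta$ at which $a$ or $b$ becomes saturated, or $\lambda+\lambda'$ reaches $\kappa$, or $r$ is completely served. Each request then takes finitely many steps. Let $\FRAC$ be the total cost of all steps, so that $\sum_t\int|f_t-f_{t-1}|\leq\FRAC$.

The one property of tents that we need is how they act against a monotone function.

\begin{lemma}\label{lem:tent}
Consider a tent step, and let $U:B\to[-1,1]$ be non-decreasing, with averages $U_L$ on $[a,r)$ and $U_R$ on $[r,b)$. Then
$$\int_B U\cdot(e-e^+)=\beta\big[(U_R-U_L)-\kappa\sigma(U_L+U_R)\big]\geq-2\kappa\beta .$$
\end{lemma}

\begin{proof}
The integral equals $-\lambda(r-a)U_L+\lambda'(b-r)U_R$, and $U_R\geq U_L$.
\end{proof}

\subsection{The cost of the dynamics}\label{sec:cost}

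For $H>0$ define
$$\varphi_H(y)=\begin{cases}H+y^2/(4H)&\text{if }|y|\leq2H,\\ |y|&\text{otherwise,}\end{cases}$$
and let $\varphi_0(y)=|y|$. Each $\varphi_H$ is convex and satisfies $0\leq\varphi_H(y)\leq|y|+H$. Moreover $\varphi_H(y)$ is non-decreasing in $H$. For $H>0$, the derivative $\varphi_H'(y)$ is $y/(2H)$ truncated to $[-1,1]$.

\begin{theorem}\label{thm:frac}
$\FRAC=O(\sqrt{\log n})\cdot\OPT$. In particular, $\kappa\cdot\FRAC=O(\OPT)$.
\end{theorem}

\begin{proof}
For an interval or a point $B$, let $H(B)$ be the largest integer $y\geq1$ for which some bounded interval $I\supseteq B$ of positive length has $|F^*|\geq y$ on at least a quarter of its length. Let $H(B)=0$ if there is no such $y$. Then $H(B)$ can only decrease as $B$ grows. For a bounded block $B$,
\begin{equation}\label{equ:H}
|\{x\in B:|F^*(x)|>H(B)\}|<|B|/4,\qquad\text{and}\qquad H(B)\geq1\ \Rightarrow\ |B|\leq4\,\OPT .
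\end{equation}
A finite family of intervals has a subfamily with the same union that covers no point more than twice. It follows that $|\{x:H(x)\geq y\}|\leq8\,|\{x:|F^*(x)|\geq y\}|$ for each integer $y\geq1$. Summing over $y$ gives $\int H(x)\,dx\leq8\,\OPT$.

We use the potential function
$$\Phi=\sum_{\text{blocks }B}\int_B\varphi_{H(B)}(e).$$
It is non-negative, is initially at most $9\,\OPT$, and does not increase when blocks merge. So we may evaluate each step with the blocks as they were before it.

A step of the first kind costs nothing and does not change $e$. In a step of the second kind $H(B)=0$. If $B$ is unbounded on the left, then $e^+\geq0$ on $B$, and the step lowers $e$. If $B$ is unbounded on the right, then $e^+\leq0$ on $B$, and the step raises $e$. In both cases $\Phi$ falls by the cost of the step.

Now consider a tent step, and write $H=H(B)$ and $\ell=\min\{r-a,b-r\}$. Call the step \emph{sparse} if $H\geq1$ and, just before the step, the unserved mass within distance $\ell/2$ of $r$ is at most $25\kappa H$.

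\begin{claim}\label{clm:drop}
A sparse step raises $\Phi$ by at most $2\kappa\beta$. Any other tent step lowers $\Phi$ by at least $\kappa\beta$.
\end{claim}

\begin{proof}
Let $U(x)$ be the derivative of $\varphi_H$ at $e^+(x)$. When $H=0$ and $e^+(x)=0$, take the subgradient $-1$ if $x<r$ and $+1$ if $x\geq r$. By \eqref{equ:mono}, $U$ is non-decreasing on $B$. By convexity, $\Phi$ falls by at least $\int_BU\cdot(e-e^+)$. Lemma~\ref{lem:tent} now gives the first assertion.

For the second, let $x_1=a+(r-a)/4$ and $x_2=b-(b-r)/4$. By monotonicity,
$$U_R-U_L\geq\big(U(x_2)-U(x_1)\big)/4 .$$
We distinguish four cases.

\emph{Case 1:} $U(x_2)-U(x_1)\geq12\kappa$. By Lemma~\ref{lem:tent}, $\Phi$ falls by at least $\beta(3\kappa-2\kappa)$.

\emph{Case 2:} $U(x_1)>1/2$. Then $e^+>H$ on $[x_1,b)$, which is at least three quarters of $B$. By \eqref{equ:H}, $f^+=F^*-e^+$ is negative on more than half of $B$, so $\sigma=-1$ by \eqref{equ:tilt}. Hence $\Phi$ falls by at least
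$$\beta\big[(1-\kappa)(U_R-U_L)+2\kappa U_R\big]\geq\kappa\beta .$$

\emph{Case 3:} $U(x_2)<-1/2$. This is symmetric to Case 2, with $\sigma=+1$.

\emph{Case 4:} none of the above. Since $12\kappa\leq1/4$, both $U(x_1)$ and $U(x_2)$ lie in $(-3/4,3/4)$. Thus $H\geq1$ and
$$e^+(x_2)-e^+(x_1)=2H\big(U(x_2)-U(x_1)\big)<24\kappa H .$$
By \eqref{equ:mono}, the left side is the unserved mass in $(x_1,x_2]$ after the step. The step itself serves at most $\kappa\leq\kappa H$. As $(x_1,x_2]$ contains every point within distance $\ell/2$ of $r$, the step is sparse.
\end{proof}

\begin{claim}\label{clm:sparse}
The heights of the sparse steps sum to $O(1+\kappa\log n)\cdot\OPT$.
\end{claim}

\begin{proof}
A tent step has $\beta\leq2\ell(\lambda+\lambda')$. So the steps with $\ell<\OPT/n$ contribute at most $2\,\OPT$. By \eqref{equ:H}, every sparse step has $\ell\leq2\,\OPT$. The remaining sparse steps therefore have $\ell\in[2^j,2^{j+1})$ for one of $O(\log n)$ integers $j$.

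Fix $j$, and divide the line into intervals $I$ of length $2^{j-1}$. Consider the sparse steps with this $j$ and with $r\in I$. At the first of them, $I$ lies within distance $\ell/2$ of $r$, and hence inside $B$. So the unserved mass in $I$ is at most $25\kappa H(B)\leq25\kappa\min_{x\in I}H(x)$. This bounds the total mass that all of these steps serve. Their heights thus sum to at most
$$8|I|\cdot25\kappa\min_{x\in I}H(x)\leq200\kappa\int_IH(x)\,dx .$$
Summing over $I$ gives $1600\kappa\cdot\OPT$ for each $j$.
\end{proof}

Let $S$ be the sum in Claim~\ref{clm:sparse}. By Claim~\ref{clm:drop}, the steps that are not sparse cost at most $(2/\kappa)(9\,\OPT+2\kappa S)$ in total. The sparse steps cost $2S$. Hence $\FRAC=O(1/\kappa+\kappa\log n)\cdot\OPT$, and Theorem~\ref{thm:frac} follows.
\end{proof}

\section{The Stability of the Dynamics}\label{sec:stable}

\subsection{Pieces and their scores}

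We will round the flow with one of two thresholds, $3/4+\bZ$ or $1/4+\bZ$. Together they divide the line as follows. Let
$$J_t=\lfloor2K_t+1/2\rfloor .$$
A \emph{piece} at time $t$ is a non-empty level set of $J_t$. It is an interval, and it is \emph{odd} or \emph{even} according to the value of $J_t$. There are at most $2n+1$ pieces. Unbounded pieces are even.

The dynamics always use the nearest remaining capacity on each side. Hence there is a number $k_t$, with $K_{t-1}\leq k_t+1$ to the left of $r_t$ and $K_{t-1}\geq k_t$ from $r_t$ on, such that
\begin{equation}\label{equ:window}
K_t(x)=\begin{cases}\min\{K_{t-1}(x),\,k_t\}&\text{if }x<r_t,\\ \max\{K_{t-1}(x)-1,\,k_t\}&\text{if }x\geq r_t.\end{cases}
\end{equation}
Let $j_t=\lfloor2k_t+1/2\rfloor$. By \eqref{equ:window}, the level sets of $J_{t-1}$ with values $j_t$, $j_t+1$ and $j_t+2$ merge into one piece, and all other pieces stay as they are. We call the level set with value $j_t+1$ the \emph{middle piece}. It is bounded and may be empty.

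Define
$$\chi(y)=1-4\dist(y,\,3/4+\bZ).$$
This function is $4$-Lipschitz, has period $1$, and takes values in $[-1,1]$. It equals $1$ at the threshold $3/4$, equals $-1$ at the threshold $1/4$, and equals $0$ at the integers. The \emph{score} $h_t(P)$ of a bounded piece $P$ is the average of $\chi(f_t)$ over $P$. An unbounded piece has score $0$.

\subsection{Approximating the scores in hindsight}

Blocks and pieces both form partitions of the line that get coarser with $t$ and end in the single set $\bR$. Each such sequence has a \emph{history tree}. Its nodes are the pairs $(B,t)$ with $B$ a part at time $t$, and the parent of $(B,t)$ is $(B',t+1)$ with $B\subseteq B'$. The root is $(\bR,n)$ and the leaves are the nodes with $t=0$. The \emph{length} of $(B,t)$ is $|B|$.

\begin{definition}
Suppose that each node of a history tree has a value in some metric space, and let $\eta>0$. The \emph{anchors} are defined from the top down. The root is an anchor of \emph{generation} $0$. Any other node is an anchor if its value is at distance more than $\eta$ from that of the nearest anchor above it, and its generation is then one more than that anchor's. The \emph{frontier} of a non-leaf anchor consists of the first anchor or leaf on each path going down from it.
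\end{definition}

The frontier of an anchor partitions its interval. Every leaf, and every anchor other than the root, lies in exactly one frontier. Anchors of the same generation have disjoint intervals.

\begin{theorem}\label{thm:stable}
Let $\delta\in(0,1]$ and let $m\geq1$ be an integer. There are a set $E\subseteq\bR$ and a real \emph{label} $a_t(P)$ for each node of the history tree of pieces, equal to $0$ for unbounded pieces, such that:
\begin{itemize}
\item[(1)] $|h_t(P)-a_t(P)|\leq\delta$ unless $P\subseteq E$;
\item[(2)] $|E|=O(\delta^{-3}/\sqrt m)\cdot\OPT$; and
\item[(3)] the \emph{breaks}, that is, the nodes whose label differs from that of their parent, have total length $O(\delta^{-4}\sqrt m)\cdot\OPT$.
\end{itemize}
\end{theorem}

\begin{proof}
Let $\eta=\delta/7$. We begin with the history tree of \emph{blocks}. On a block, $f_t$ is constant modulo $1$. Take this element of the circle $\bR/\bZ$ as the value of the node. Unbounded blocks have value $0$, so every anchor other than the root is bounded. Let $L_i$ be the total length of the anchors of generation $i$, and let $L=L_1+\dots+L_m$.

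\begin{claim}\label{clm:jump}
$L=O(\eta^{-2}\sqrt m)\cdot\OPT$.
\end{claim}

\begin{proof}
Let $H=\sqrt m$ and $\psi=\varphi_H-H$, so that $0\leq\psi(y)\leq|y|$. Let
$$\Delta(y',y)=\psi(y')-\psi(y)-\psi'(y)(y'-y)\geq0 .$$
For a node $(B,t)$ let $\Psi(B,t)=\int_B\psi(e_t)$.

Fix a non-leaf anchor $(B,t)$. For $x\in B$, let $\tau(x)$ be the time of the frontier node that contains $x$, and write $e_\tau(x)=e_{\tau(x)}(x)$. Then $e_\tau-e_t$ is the sum of $e-e^+$ over the steps made between the frontier and the anchor. Each of these steps is included on its whole support, since all steps of one request change $e$ only inside a single block of the resulting partition. Each step is counted for at most one anchor.

If $B$ is bounded, then the steps that change $e$ are tent steps. By \eqref{equ:mono}, $\psi'(e_t)$ is non-decreasing on $B$, so Lemma~\ref{lem:tent} applies to each of them. If $(B,t)$ is the root, then $\psi'(e_t)=0$. In either case,
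\begin{equation}\label{equ:breg}
\sum_{\text{frontier}}\Psi\ \geq\ \Psi(B,t)+\int_B\Delta(e_\tau,e_t)-2\kappa\sum\beta ,
\end{equation}
where the last sum is over the tent steps between the frontier and the anchor.

The values of $\Psi$ at the leaves sum to at most $\OPT$. By Theorem~\ref{thm:frac}, the quantity $2\kappa\beta$ summed over all tent steps is $O(\OPT)$. Adding \eqref{equ:breg} over all non-leaf anchors, we find that the integrals of $\Delta$ sum to $O(\OPT)$. Adding it only over those of generation at least $i$, we find that $\Psi$ sums to $O(\OPT)$ over the anchors of generation $i$.

Now let $x$ lie in an anchor of generation $i+1$, and let $(B,t)$ be the anchor of generation $i$ above it. The two values differ by more than $\eta$ on the circle, so $|e_\tau(x)-e_t(x)|>\eta$. If $|e_t(x)|\leq H$, then $\Delta(e_\tau(x),e_t(x))\geq\eta^2/(4H)$. Such points contribute $O(H/\eta^2)\cdot\OPT$ to $L$ over all generations together. If $|e_t(x)|>H$, then $\psi(e_t(x))\geq H/4$. Such points contribute $O(\OPT/H)$ in each generation. Hence $L=O(H/\eta^2+m/H)\cdot\OPT$.
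\end{proof}

For a point $x$ and a time $t$, take the nearest anchor of generation less than $m$ at or above the block of $x$ at time $t$. Let $\tilde\chi_t(x)$ be $\chi$ applied to the value of this anchor. Let $E_0$ be the union of the anchors of generation $m$. Since $L_1\geq L_2\geq\cdots$, we have $|E_0|\leq L/m$. By construction,
\begin{equation}\label{equ:tilde}
|\tilde\chi_t-\chi(f_t)|\leq4\eta\ \text{ outside }E_0,\qquad\sum_t\int|\tilde\chi_t-\tilde\chi_{t-1}|\leq2L,\qquad\int\tilde\chi_0^2\leq L .
\end{equation}
The second bound holds because $\tilde\chi_t(x)$ changes at most once for each anchor of generation $1,\dots,m-1$ that contains $x$. The third holds because $\tilde\chi_0$ vanishes outside the anchors of generation $1$.

We turn to the history tree of \emph{pieces}. Give a bounded node $(P,t)$ the value $g$ equal to the average of $\tilde\chi_t$ over $P$, and give unbounded nodes the value $0$. Define anchors with the same $\eta$. Let $a_t(P)$ be the value of the nearest anchor at or above $(P,t)$. Unbounded pieces receive label $0$, and the breaks are the anchors other than the root.

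Let $E$ be the union, over all times, of the bounded pieces $P$ with $|P\cap E_0|>\eta|P|$. The maximal such pieces are disjoint, so $|E|\leq|E_0|/\eta$. With Claim~\ref{clm:jump} this gives (2). For any other piece, \eqref{equ:tilde} gives $|g-h_t(P)|\leq4\eta+2\eta$. Its label is within $\eta$ of $g$, which gives (1).

For (3), consider a bounded non-leaf anchor $(P,t)$ with value $g$, whose frontier consists of pieces $P_i$ with values $g_i$. Then
$$\sum_i|P_i|(g_i-g)^2=\sum_i|P_i|g_i^2-|P|g^2+2g\Big(|P|g-\sum_i|P_i|g_i\Big).$$
The last term is at most twice the integral over $P$ of the variation of $\tilde\chi$ between the frontier and the anchor. For the root, the same identity holds with $g=0$ and with the unbounded pieces omitted. Adding over all non-leaf anchors and using \eqref{equ:tilde}, we get
$$\eta^2\sum_{\text{breaks}}|P|\ \leq\ \int\tilde\chi_0^2+4L\ \leq\ 5L .$$
Claim~\ref{clm:jump} now gives (3).
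\end{proof}

\section{Rounding the Dynamics Deterministically}\label{sec:round}

\subsection{From colorings to plans}

A \emph{coloring} gives each piece, at each time, a color in $\{0,1\}$. Write $c_t(x)$ for the color of the piece containing $x$ at time $t$. The function $\lfloor(J_t+c_t)/2\rfloor$ is non-decreasing for every coloring. It runs from $0$ to $n-t$, and equals $K_0$ at time $0$. An online coloring therefore defines a plan, whose flow is
$$F_t=G_t+\lfloor(J_t+c_t)/2\rfloor=\lfloor f_t+1/4+c_t/2\rfloor .$$
Color $0$ rounds at the threshold $3/4+\bZ$ and color $1$ rounds at $1/4+\bZ$. The color affects $F_t$ only on odd pieces.

\begin{definition}
A coloring is \emph{safe} if every piece of score greater than $1/2$ has color $1$, and every piece of score less than $-1/2$ has color $0$. A \emph{recoloring} is a pair $(x,t)$ such that $x$ lies in an odd piece at time $t$ and $c_t(x)\neq c_{t-1}(x)$. The \emph{size} of a set of such pairs is the sum over $t$ of the length of the corresponding set of points $x$.
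\end{definition}

\begin{lemma}\label{lem:safe}
The plan of a safe coloring costs at most $16\,\FRAC$ plus the total size of its recolorings.
\end{lemma}

\begin{proof}
At time $t$, first replace $f_{t-1}$ by $f_t$ while every point keeps its old color, and then change the colors. The second stage is paid for by the recolorings. In the first stage the rounded flow changes by at most $1$ at each point, since $|f_t-f_{t-1}|\leq1$. We show that the set where it changes has length at most $16\int|f_t-f_{t-1}|$.

Outside the middle piece, $\lfloor2f+1/2\rfloor$ changes by $0$ or $\pm2$. So there the rounded flow can change only where $|f_t-f_{t-1}|>1/2$.

Let $P$ be the middle piece and let $z=j_t/2+1/4$. Then $K_{t-1}\in[z,z+1/2)$ on $P$, and $k_t\in[z-1/2,z)$. By \eqref{equ:window}, the flow at $x\in P$ falls by $K_{t-1}(x)-k_t$ if $x<r_t$, crossing $z$ modulo $1$. It rises by $k_t+1-K_{t-1}(x)$ if $x\geq r_t$, crossing $z+1/2$ modulo $1$. Exactly one $y\in\{z,z+1/2\}$ is a threshold for the color of $P$.

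Suppose that $y=z$, so that only the points left of $r_t$ change their rounded flow. If $k_t\leq z-1/4$, the flow at each of them moves by at least $1/4$, which suffices. Otherwise the flow moves by more than $1/4$ at the points $x\geq r_t$ of $P$, and by at least $K_{t-1}(x)-z$ at the others. Thus
$$|f_t-f_{t-1}|\geq\tfrac12\dist(f_{t-1},\,y+\bZ)\qquad\text{throughout }P .$$
The average of this distance over $P$ is $(1-h_{t-1}(P))/4$ for color $0$, and $(1+h_{t-1}(P))/4$ for color $1$. By safety it is at least $1/8$. Hence $\int_P|f_t-f_{t-1}|\geq|P|/16$. The case $y=z+1/2$ is the same, with left and right exchanged and with the subcases $k_t\geq z-1/4$ and $k_t<z-1/4$.
\end{proof}

\subsection{Our coloring algorithm}

Unbounded pieces get color $0$. The \emph{level} of a bounded piece $P$ is $\lfloor\log|P|\rfloor$. Let $D=\lceil\log\log n\rceil$, and for $k=-1,0,\dots,D+1$ let
$$\delta_k=\frac1{12(k+2)^2}.$$

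For $0\leq k\leq D$, a \emph{tier of rank $k$} is a set of levels $\{i2^k,\dots,(i+1)2^k-1\}$ with $i\in\bZ$. Its \emph{cells} are the intervals $[j\Lambda,(j+1)\Lambda)$ with $j\in\bZ$, where $\Lambda=2^{(i+1)2^k}$. A \emph{district} of rank $k$ is a tier of rank $k$ together with one of its cells. A bounded piece \emph{belongs} to a district if its level is in the tier and its left endpoint is in the cell. So it belongs to exactly one district of each rank. The points of the piece are then said to \emph{visit} the district.

Every visitor lies in the district's \emph{double cell} $[j\Lambda,(j+2)\Lambda)$. Hence a point visits at most two districts of each tier. It never returns to a district it has left, since its piece only grows.

Each bounded piece has \emph{references} $q_{-1},q_0,\dots,q_{D+1}$, computed as follows at each time $t=0,\dots,n$ once the pieces are known.

\begin{itemize}
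\item \emph{The piece's own reference $q_{-1}$.} A piece at time $t$ contains at most one piece of time $t-1$ that has the same level. If it contains none, $q_{-1}$ is set to its score. Otherwise it inherits $q_{-1}$ from that piece, and if the inherited value differs from its score by more than $\delta_{-1}$, then $q_{-1}$ is \emph{reset} to the score.

\item \emph{The district references $q_0,\dots,q_D$.} The reference $q_k$ is a number stored by the piece's district of rank $k$. For each point that has visited it, a district records the score of that point's piece at its first visit. The district holds a \emph{review} when it is first visited, and again whenever the length of its set of visitors so far is at least twice what it was at the previous review. At a review it computes a median, by length, of the recorded scores. At the first review its reference is set to this median. At later reviews its reference is \emph{reset} to the median if the two differ by more than $\delta_k/2$.

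\item \emph{The default reference} is $q_{D+1}=0$.
\end{itemize}

Let $b_{D+1}=0$ and $b_k=b_{k+1}+\delta_k+\delta_{k+1}$. Starting from $c^{D+1}=0$, define for $k=D,D-1,\dots,-1$
$$c^k=\begin{cases}1&\text{if }q_k>b_k,\\ 0&\text{if }q_k<-b_k,\\ c^{k+1}&\text{otherwise.}\end{cases}$$
The color of the piece is $c^{-1}$. In words, a smaller district overrules a larger one only when its own reference is more extreme by a margin.

The coloring is safe. Indeed, $q_{-1}$ is always within $\delta_{-1}$ of the score, and $b_{-1}+\delta_{-1}\leq2\sum_k\delta_k<1/2$. Our algorithm applies Lemma~\ref{lem:plan} to the plan of this coloring.

\begin{theorem}\label{thm:main}
There is a deterministic $O(\sqrt{\log n})$-competitive algorithm for online matching on the line.
\end{theorem}

\begin{proof}
By Theorem~\ref{thm:frac} and Lemmas~\ref{lem:plan} and~\ref{lem:safe}, it suffices to show that the recolorings have size $O(\sqrt{\log n})\cdot\OPT$. If $\OPT=0$, then $f_t=0$ for all $t$ and there are no odd pieces. So assume $\OPT>0$.

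An odd piece has $|f_t|\geq1/4$ throughout, so its length is at most $4\,\FRAC$. The recolorings $(x,t)$ for which the piece of $x$ at time $t-1$ is shorter than $\OPT/n^2$ have size at most $n(2n+1)\OPT/n^2\leq3\,\OPT$, and we disregard them. In each remaining recoloring, the pieces of $x$ at times $t-1$ and $t$ both have length in $[\OPT/n^2,\,4\,\FRAC]$. This range meets $O(\log n)$ levels. Call a tier, and each of its districts, \emph{relevant} if it contains one of these levels. The number $m_k$ of relevant tiers of rank $k$ is $O(2^{-k}\log n)$.

For each $k\in\{0,\dots,D\}$, apply Theorem~\ref{thm:stable} with $\delta=\delta_k/4$ and $m=m_k$. For a district $v$ of rank $k$, consider the first time at which its double cell lies inside a single piece, and let $a_v$ be the label of that piece at that time. Call a point \emph{atypical} for $v$ if, at some time when it visits $v$, the score of its piece differs from $a_v$ by more than $\delta_k/4$. Let $w_v$ be the length of the set of atypical points.

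\begin{claim}\label{clm:atypical}
The sum of $w_v$ over the relevant districts of rank $k$ is $O\big((k+2)^8\sqrt{2^{-k}\log n}\big)\cdot\OPT$.
\end{claim}

\begin{proof}
The points of $E$ contribute at most $2m_k|E|$. Let $x\notin E$ be atypical for $v$. Then at some time when $x$ visits $v$, the label of its piece differs from $a_v$. This happens before the double cell of $v$ lies inside a single piece. So between these two times $x$ lies in a break $P$. This break does not contain the double cell, and its level is in the tier of $v$ or higher.

Fix a break $P$, and add up the lengths of its intersections with all such double cells of rank $k$. The tier containing the level of $P$ contributes at most $2|P|$. In a lower tier the cell length satisfies $\Lambda\leq|P|$. There at most four double cells meet $P$ without lying inside it, and they contribute at most $8\Lambda$. The values of $\Lambda$ are distinct powers of $2$, so the lower tiers contribute at most $16|P|$ in all. The claim now follows from parts (2) and (3) of Theorem~\ref{thm:stable}.
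\end{proof}

Call a point an \emph{outlier} for a district $v$ of rank $k$ if, at some time when it visits $v$, the score of its piece differs from the reference of $v$ by more than $\delta_k$. Call a reset of $v$ \emph{early} if the visitors of $v$ so far have length at most $2w_v$, and \emph{late} otherwise.

\begin{claim}\label{clm:outlier}
The outliers of $v$ have length at most $5w_v$. The lengths of the sets of visitors at the early resets sum to at most $4w_v$. There is at most one late reset.
\end{claim}

\begin{proof}
The length of the set of visitors at least doubles from one review to the next, which gives the second assertion.

Let $t^*$ be the first review at which the visitors have length more than $2w_v$, with $t^*=\infty$ if there is none. The points that visit $v$ before time $t^*$ have length at most $4w_v$. From $t^*$ on, more than half of the recorded scores are within $\delta_k/4$ of $a_v$, and hence so is every computed median. The reference is therefore within $3\delta_k/4$ of $a_v$ from $t^*$ on. So a point that is an outlier at such a time is atypical, which gives the first assertion.

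After a late reset, the reference is within $\delta_k/4$ of $a_v$. It is then within $\delta_k/2$ of every later median, and is never reset again.
\end{proof}

We need a similar notion for the default reference. Call a point a \emph{default outlier} if at some time its piece has a score of absolute value more than $\delta_{D+1}$. Apply Theorem~\ref{thm:stable} with $\delta=\delta_{D+1}$ and $m=1$. The root has label $0$, so each default outlier lies in $E$ or in a break. The default outliers thus have length
\begin{equation}\label{equ:default}
O\big((D+3)^8\big)\cdot\OPT=O(\sqrt{\log n})\cdot\OPT .
\end{equation}

We can now charge the recolorings. Say that rank $k\in\{-1,\dots,D\}$ is \emph{loud} for a piece if
$$|q_k-q_{k+1}|>\delta_k+\delta_{k+1}=b_k-b_{k+1}.$$
If rank $k$ is not loud, then $c^k=c^{k+1}$. Indeed, $q_k>b_k$ then implies $q_{k+1}>b_{k+1}$, and likewise for the negative sign. For $k=D$, neither inequality can occur.

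Consider a recoloring $(x,t)$. Since $c^{D+1}$ never changes, there is a rank $k$ such that, for the piece of $x$, the value $c^k$ changes at time $t$ while $c^{k+1}$ does not. Assign the recoloring to one such $k$. Then $q_k$ changes at time $t$, and rank $k$ is loud at time $t-1$ or at time $t$. At that time, the score is more than $\delta_k$ away from $q_k$, or more than $\delta_{k+1}$ away from $q_{k+1}$.

\emph{Case 1: $0\leq k\leq D$.} Either $x$ changes its district of rank $k$, or this district is reset. By Claim~\ref{clm:outlier}, the recolorings caused by early resets of $v$ have size at most $4w_v$.

For any other recoloring, let $v$ be the district of rank $k$ that $x$ visits at the loud time. At time $t$, either $x$ enters $v$, or $x$ leaves $v$, or $v$ has its late reset. So there are at most three such recolorings for each pair $(x,v)$. Moreover, $x$ is an outlier for $v$, or for its district of rank $k+1$ at the loud time, or (if $k=D$) a default outlier. The districts involved are relevant, and we charge the recoloring to this outlier.

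While it stays in one district of rank $k+1$, a point visits at most four districts of rank $k$. A point also visits only $O(1)$ relevant districts of rank $D$, since $m_D=O(1)$. So each outlier of each relevant district, and each default outlier, is charged $O(1)$ times.

\emph{Case 2: $k=-1$.} The score is always within $\delta_{-1}$ of $q_{-1}$. So at the loud time $x$ is an outlier for its district of rank $0$, which is relevant. Either the level of $x$'s piece changes at time $t$, or its reference $q_{-1}$ is reset. Changes of level charge each outlier of a district of rank $0$ at most twice.

Consider a reset at time $t$, in a piece $P$ of level $i$. Let $P'\subseteq P$ be the piece of level $i$ at which the inherited reference was set, at a time $t'<t$. Then
$$\delta_{-1}2^i<|P|\cdot|h_t(P)-h_{t'}(P')|\leq4\int_{P'}|f_t-f_{t'}|+2|P\setminus P'| .$$
So $|P\setminus P'|>\delta_{-1}2^i/4$ or $\int_{P'}|f_t-f_{t'}|>\delta_{-1}2^i/8$. The first alternative occurs at most $4/\delta_{-1}=O(1)$ times while a given point stays at level $i$. These resets therefore charge each outlier $O(1)$ times. Under the second alternative, $|P|=O\big(\int_{P'}|f_t-f_{t'}|\big)$. The sets $P'\times(t',t]$ of distinct resets are disjoint, so these resets contribute $O(\FRAC)$ in total.

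Combining the two cases with Claims~\ref{clm:atypical} and~\ref{clm:outlier} and with \eqref{equ:default}, the recolorings have size
$$O(\FRAC)+O(\sqrt{\log n})\cdot\OPT\cdot\Big(1+\sum_{k\geq0}(k+2)^8\,2^{-k/2}\Big).$$
The series converges. By Theorem~\ref{thm:frac} the total is $O(\sqrt{\log n})\cdot\OPT$, which proves Theorem~\ref{thm:main}.
\end{proof}

\begin{remark}
The factor $2^{-k/2}$ in the last series comes from applying Theorem~\ref{thm:stable} with a different $m$ at each rank. With a single $m=\Theta(\log n)$, the same argument would lose a power of $\log\log n$.
\end{remark}

\begin{thebibliography}{99}
\small

\bibitem{ABNPS14} A.~Antoniadis, N.~Barcelo, M.~Nugent, K.~Pruhs, and M.~Scquizzato. A $o(n)$-competitive deterministic algorithm for online matching on a line. In \emph{WAOA}, 2014.

\bibitem{ACEPS20} A.~Antoniadis, C.~Coester, M.~Eli\'a\v{s}, A.~Polak, and B.~Simon. Online metric algorithms with untrusted predictions. In \emph{ICML}, 2020.

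\bibitem{AFT18} A.~Antoniadis, C.~Fischer, and A.~T\"onnis. A collection of lower bounds for online matching on the line. In \emph{LATIN}, 2018.

\bibitem{AAP23} S.~Arndt, J.~Ascher, and K.~Pruhs. An $O(\log n)$-competitive posted-price algorithm for online matching on the line. arXiv:2310.12394, 2023.

\bibitem{BCK14} M.~Braverman, J.~Chen, and S.~Kannan. Optimal provision-after-wait in healthcare. In \emph{ITCS}, 2014.

\bibitem{CEFJ15} I.~R. Cohen, A.~Eden, A.~Fiat, and {\L}.~Je\.z. Pricing online decisions: beyond auctions. In \emph{SODA}, 2015.

\bibitem{FMV26} J.~Fakcharoenphol, P.~Manurangsi, and P.~Vajanopath. $O(1)$-competitive stochastic online metric matching in general metrics. arXiv:2611.39159, 2026.

\bibitem{FK26} C.~Fan and M.~Kang. Constant competitive ratios for stochastic online metric matching. arXiv:2611.40856, 2026.

\bibitem{FHK05} B.~Fuchs, W.~Hochst\"attler, and W.~Kern. Online matching on a line. \emph{Theoretical Computer Science}, 332, 2005.

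\bibitem{GGPW19} A.~Gupta, G.~Guruganesh, B.~Peng, and D.~Wajc. Stochastic online metric matching. In \emph{ICALP}, 2019.

\bibitem{GL12} A.~Gupta and K.~Lewi. The online metric matching problem for doubling metrics. In \emph{ICALP}, 2012.

\bibitem{JKRW98} R.~L. Jones, R.~Kaufman, J.~M. Rosenblatt, and M.~Wierdl. Oscillation in ergodic theory. \emph{Ergodic Theory and Dynamical Systems}, 18, 1998.

\bibitem{KP93} B.~Kalyanasundaram and K.~Pruhs. Online weighted matching. \emph{Journal of Algorithms}, 14, 1993.

\bibitem{KP98} B.~Kalyanasundaram and K.~Pruhs. On-line network optimization problems. In \emph{Online Algorithms: The State of the Art}, Springer, 1998.

\bibitem{KMV94} S.~Khuller, S.~G. Mitchell, and V.~V. Vazirani. On-line algorithms for weighted bipartite matching and stable marriages. \emph{Theoretical Computer Science}, 127, 1994.

\bibitem{KN03} E.~Koutsoupias and A.~Nanavati. The online matching problem on a line. In \emph{WAOA}, 2003.

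\bibitem{L76} D.~L\'epingle. La variation d'ordre $p$ des semi-martingales. \emph{Z. Wahrscheinlichkeitstheorie verw. Gebiete}, 36, 1976.

\bibitem{LP09} L.~Levine and Y.~Peres. Strong spherical asymptotics for rotor-router aggregation and the divisible sandpile. \emph{Potential Analysis}, 30, 2009.

\bibitem{MN20} N.~Megow and L.~N\"olke. Online minimum cost matching with recourse on the line. In \emph{APPROX}, 2020.

\bibitem{NR17} K.~Nayyar and S.~Raghvendra. An input sensitive online algorithm for the metric bipartite matching problem. In \emph{FOCS}, 2017.

\bibitem{PS23} E.~Peserico and M.~Scquizzato. Matching on the line admits no $o(\sqrt{\log n})$-competitive algorithm. \emph{ACM Transactions on Algorithms}, 19, 2023.

\bibitem{R18} S.~Raghvendra. Optimal analysis of an online algorithm for the bipartite matching problem on a line. In \emph{SoCG}, 2018.

\bibitem{S79} J.-O. Str\"omberg. Bounded mean oscillation with Orlicz norms and duality of Hardy spaces. \emph{Indiana University Mathematics Journal}, 28, 1979.

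\end{thebibliography}

\end{document}
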